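# The Geometric Whitney Problem in Every Order of Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geometric Whitney problem asks when a metric space is close to a Riemannian manifold with prescribed bounds on its geometry. It has been solved for bounds on the sectional curvature. We solve it for bounds on any number of covariant derivatives of the curvature, and for metric tensors of any non-integer Hölder class $C^s$. The answer is a finiteness principle. For a space that is roughly Euclidean at a given scale, it suffices to compare subsets with a bounded number of points to polynomial metrics. The conditions are necessary up to constants, and the data may be much sparser than their accuracy. As a consequence, we characterize $C^s$ Riemannian manifolds, $s>2$, among geodesic spaces of the right dimension with uniformly extendable geodesics, by a condition on boundedly many points.

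## 1. Introduction

In inverse problems and manifold learning, a geometric object is often observed only through distances between finitely many of its points. One must then decide whether the distances come from a Riemannian manifold, and how regular that manifold can be. For functions on a subset of $\mathbb R^n$, the corresponding question is the extension problem of Whitney (1934).

Fefferman, Ivanov, Kurylev, Lassas and Narayanan (2020), cited below as FIKLN, formulated the geometric version. Their Question B asks when a metric space is well approximated by a manifold with given bounds on its geometry. They proved that if all $r$-balls of an almost intrinsic space are $\delta$-close to Euclidean balls, then the space is close to a manifold with sectional curvature $O(\delta r^{-3})$. Reconstruction from noisy distances has since been studied by Fefferman, Ivanov, Lassas and Narayanan (2020) and Huang, Jiradilok and Mossel (2026), among others.

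Two other lines of work are closely related. For functions, the finiteness principle of Brudnyi and Shvartsman (1994) and Fefferman (2005) reduces smooth extension to subsets of bounded cardinality; O'Neill (2023) treats a Whitney problem for submanifolds of Euclidean space. In metric geometry, Cheeger and Colding (1997) showed that a complete space that is nearly Euclidean at all small scales is a topological manifold. Berestovskii (1975) and Nikolaev (1983) showed that two-sided Alexandrov curvature bounds produce a $C^{1,\alpha}$ metric tensor. Nikolaev (1989, 1999) also gave coordinate-free axioms for smoother metrics. These concern infinitesimal properties of a length space and do not apply to finite or inexact data.

Whitney's problem is posed, and solved, in every order of smoothness. To our knowledge, its geometric version has remained open beyond bounded curvature. Comparison with Euclidean balls cannot go further, since the $r$-balls of the round sphere already differ from them at order $r^3$. Comparison with curved models raises a new difficulty: distances determine a model only up to a nonlinear change of coordinates, which must be recovered together with all its derivatives. We recover it from distance coordinates and control it by local polynomial interpolation of the squared distance.

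We make three contributions. First, Theorem 4.1 constructs a manifold whose curvature and first $m$ covariant derivatives are bounded and which fits the data with error $O(r^{m+3})$ at scale $r$. Only subsets with at most $\binom{n+m+3}{n}+2$ points have to be tested at this accuracy. The spacing of the data may be comparable to $r$, whereas FIKLN require spacing comparable to the error. Second, Theorem 4.2 gives the corresponding result for $C^s$ metric tensors, and Proposition 4.1 shows that the hypotheses of both theorems are necessary up to constants. Third, Theorem 4.3 characterizes $C^s$ Riemannian manifolds in terms of their distances.

Section 2 introduces the model metrics, and Section 3 states the conditions and describes the local construction. The results are in Section 4, followed by a discussion in Section 5. The appendices contain the proofs.

## 2. Preliminaries on Polynomial Metrics

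### 2.1 Notation

Fix integers $n\ge2$ and $k\ge0$. The letters $C,c$ and all implied constants depend only on $n$ and $k$, on the exponent $s$ when one is present, and on the order of any derivative being estimated. Euclidean balls are written $B(u,R)$, and balls of a metric space $(X,d)$ are written $B_X(x,R)$. The *distortion* of a map between metric spaces is the supremum of the absolute changes that it makes to distances. Manifolds have no boundary and may be disconnected.

A map is *uniformly smooth* if its derivatives of each positive order are bounded by such constants. We write $F=O(a)$ for a bound on the values of $F$, and
$$F=O_r(a)\quad\text{if}\quad|\partial^\beta F|\le C_\beta\,a\,r^{-|\beta|}\ \text{ for every multi-index }\beta .$$

For non-integer $s>0$, a Riemannian manifold has *$C^s$ charts of radius $R$ and norm $\Lambda$* if every point is the center of a chart defined on $B(0,R)$ in which $g(0)=I$, $\frac12I\le g\le2I$ and $\|g\|_{C^s}\le\Lambda$.

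### 2.2 Model Metrics

A *model* is a metric $g=I+h$, where $h$ is a symmetric matrix of polynomials on $\mathbb R^n$ of degree at most $k$, with $h(0)=0$ and all coefficients in $[-1,1]$. We fix a ball $\mathbb B$ about the origin on which every model satisfies $\frac12I\le g\le2I$, and let $d_g$ be the Riemannian distance of $(\mathbb B,g)$.

The models form a compact family of smooth metrics. Hence there is a smaller fixed ball on whose square $d_g^2$ is uniformly smooth, and there
$$g(u)=-\tfrac12\,\partial_u\partial_vd_g^2(u,v)\big|_{v=u},\qquad d_g(u,v)=|u-v|\,\{1+O(|u|+|v|)\}.\tag{2.1}$$
All computations below take place in this smaller ball. Bounding the coefficients by one is only a normalization, since any other bound reduces to it by scaling.

## 3. Problem Setting and Local Construction

### 3.1 Problem Setting

Let $(X,d)$ be a metric space, let $\varepsilon>0$ be small, and put
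$$N=\binom{n+k+2}{n}+2 .$$
We consider a scale $r$ and an accuracy $\delta$ with
$$0<r\le\varepsilon,\qquad r^{k+2}\le\delta\le\varepsilon r.\tag{3.1}$$

**Condition F$(r)$.** For every $x\in X$ there is a map $E_x:B_X(x,r)\to\mathbb R^n$ with $E_x(x)=0$ and distortion at most $\varepsilon r$, such that every point of $B(0,r)$ is within $\varepsilon r$ of its image.

**Condition P$(r,\delta)$.** For every $x\in X$ and every $A\subset B_X(x,r)$ with $x\in A$ and $|A|\le N$, there are a model $g$ and a map $f:A\to(\mathbb B,d_g)$ with $f(x)=0$ and distortion at most $\delta$.

Condition F is coarse. It fixes the dimension and excludes large holes, and $\varepsilon$ need not decrease with $r$. All information about smoothness is in Condition P. The model in that condition may depend on $A$, and no compatibility between different models is assumed.

### 3.2 Grids and Distance Coordinates

Put $\ell=r/1000$ and
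$$\Gamma=\{\beta/(k+2):\beta\in\mathbb Z_{\ge0}^n,\ |\beta|\le k+2\}.$$
This set has $N-2$ points and contains $0$ and the basis vectors $e_1,\dots,e_n$. It is unisolvent for polynomials of degree at most $k+2$ (Nicolaides, 1972). By Condition F, we can choose for each $x$ a *grid*
$$Z_x=\{z_\lambda:\lambda\in\Gamma\}\subset B_X(x,2\ell),\qquad z_0=x,\qquad|E_x(z_\lambda)-\ell\lambda|\le\varepsilon r .$$

A *fit* on a set $S\subset X$ is a pair $(g,f)$, where $g$ is a model and $f:S\to B(0,2r)$ has distortion $O(\delta)$ with respect to $d_g$. Condition P supplies fits, because $g\ge\frac12I$.

Let $(g,f)$ be a fit on a set containing a grid $Z$, and write $p_0=f(z_0)$ and $p_a=f(z_{e_a})$. For $a=1,\dots,n$, define
$$\psi_a(u)=\frac{d_g^2(u,p_0)-d_g^2(u,p_a)}{2\ell},\qquad\psi_a^X(y)=\frac{d^2(y,z_0)-d^2(y,z_{e_a})}{2\ell}.\tag{3.2}$$
Distance coordinates of this kind are classical; see Gromov (1999, §8.19). Two fits on the same grid give maps $\psi$ and $\psi'$, and we compare them through
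$$\varphi=(\psi')^{-1}\circ\psi .\tag{3.3}$$
The derivatives of $\varphi$ are bounded independently of $r$. Agreement of the two models on the grid therefore implies agreement everywhere, with derivatives (Lemma A.3). The two additional points in $N$ are used to test an arbitrary pair against the grid (Lemma A.4).

## 4. Approximation Theory

### 4.1 Bounded Derivatives of Curvature

**Theorem 4.1 (Finiteness principle).** *There is $\varepsilon_0=\varepsilon_0(n,k)>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, assume (3.1), and let $X$ satisfy Conditions F$(r)$ and P$(r,\delta)$. Then there are a complete smooth Riemannian $n$-manifold $M$ and a map $\iota:X\to M$ such that:*

1. *$|d_M(\iota y,\iota y')-d(y,y')|\le C\delta$ whenever one of the two distances is at most $r/1000$;*
2. *$\iota(X)$ is $C\varepsilon r$-dense in $M$;*
3. *$\operatorname{inj}M\ge r/1000$, and $|\nabla^j\mathrm{Rm}|\le C_j(1+\delta r^{-3-j})$ for every $j\ge0$.*

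With $k=m+1$ and $\delta=r^{m+3}$, the tensors $\mathrm{Rm},\dots,\nabla^m\mathrm{Rm}$ are bounded independently of $r$. For $m=0$, scaling recovers the curvature bound of FIKLN up to constants.

For dense data the approximation is global. Following FIKLN, call $X$ *$\delta$-intrinsic* if any two points are joined by a chain $y_0,\dots,y_T$ with steps shorter than $\delta$ such that $d(y_a,y_b)+d(y_b,y_c)<d(y_a,y_c)+\delta$ for $a<b<c$.

**Corollary 4.1 (Global approximation).** *In Theorem 4.1, suppose also that $X$ is $\delta$-intrinsic. Suppose that each $B_X(x,r)$ maps to a model, with $x\mapsto0$, distortion at most $\delta$, and image $\delta$-dense in $B(0,r/2)$. Then $M$ and $\iota$ can be chosen so that $\iota(X)$ is $C\delta$-dense and, for all $y,y'\in X$,*
$$|d_M(\iota y,\iota y')-d(y,y')|\le C\delta\{1+d(y,y')/r\}.$$

### 4.2 Hölder Metric Tensors

Fractional smoothness is detected by using a range of scales.

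**Theorem 4.2 (Hölder regularity).** *Let $s>0$ be a non-integer and $k=\lfloor s\rfloor$. There is $\varepsilon_0=\varepsilon_0(n,s)>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, $r_0>0$, $\max(r_0,r_0^s)\le\varepsilon$ and $0\le\rho\le r_0$. Suppose that $X$ satisfies Conditions F$(r)$ and P$(r,r^{s+1})$ for all positive $r\in[\rho,r_0]$.*

*Then there are a complete $n$-manifold $M$ with $C^s$ charts of radius $r_0/1000$ and norm $C$, and a map $\iota:X\to M$, such that*
$$|d_M(\iota y,\iota y')-d(y,y')|\le C\max\{d(y,y'),\rho\}^{s+1}\tag{4.1}$$
*whenever one of the two distances is at most $r_0/2000$. The image is $C\varepsilon\rho$-dense if $\rho>0$, and dense if $\rho=0$. If $\rho=0$ and $X$ is a complete length space, then $\iota$ is an isometry onto $M$.*

The next result is the converse of both theorems. Its smallness assumptions can be arranged by scaling.

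**Proposition 4.1 (Necessity).** *Let $s>0$ and $k=\lceil s\rceil-1$. For each small $\varepsilon$ there is $c=c(n,s,\varepsilon)>0$ such that the following holds for $r\le c$. Let $M$ be a complete $n$-manifold satisfying one of these conditions:*

- *$s=m+2$ with $m\ge0$ an integer, $M$ is smooth, $\operatorname{inj}M\ge10r$, and $|\nabla^j\mathrm{Rm}|\le c$ for $j\le m$;*
- *$s$ is not an integer, and $M$ has $C^s$ charts of radius $10r$ in which $\|g-I\|_{C^s}\le c$.*

*Let $r^{s+1}\le\delta\le\varepsilon r/10$. Suppose that $\iota:X\to M$ has $\varepsilon r/10$-dense image, and changes distances by at most $\delta/2$ whenever one of the two distances is at most $3r$. Then $X$ satisfies Conditions F$(r)$ and P$(r,\delta)$.*

### 4.3 A Metric Characterization

Say that geodesics in $X$ are *uniformly extendable* if, for some $a>0$, any two points at distance less than $a$ lie on a minimizing segment that continues for length $a$ beyond each of them.

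**Theorem 4.3 (Characterization).** *Let $s>0$ be a non-integer, let $k=\lfloor s\rfloor$, and let $X$ be a complete geodesic space. The following are equivalent.*

*(a) $X$ is isometric to a Riemannian $n$-manifold with $C^s$ charts of some positive radius and finite norm.*

*(b) After multiplying $d$ by a constant, Conditions F$(r)$, with $\varepsilon=\varepsilon_0(n,s)$, and P$(r,r^{s+1})$ hold for all sufficiently small $r$.*

*If $s>2$, they are also equivalent to:*

*(c) $X$ has Hausdorff dimension $n$, its geodesics are uniformly extendable, and, after multiplying $d$ by a constant, Condition P$(r,r^{s+1})$ holds for all sufficiently small $r$.*

The equivalence of (a) and (c) is a higher-order counterpart of the Berestovskii–Nikolaev theorem, with $N$-point subsets in place of comparison triangles.

## 5. Discussion and Future Work

For spaces that are roughly Euclidean at the scale considered, the results determine the achievable smoothness up to constants. Three questions remain. We do not claim that $N$ is optimal. Condition F excludes sets with large holes, so the theorems do not describe arbitrary subsets of manifolds. Finally, finite data are fitted to the natural accuracy $r^{s+1}$, and exact interpolation is not addressed.

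## Appendix A. Auxiliary Interpolation Results

In Appendices A and B we assume (3.1) and Conditions F$(r)$ and P$(r,\delta)$. Only finitely many smallness conditions are imposed on $\varepsilon$.

Let $(g,f)$ be a fit on a grid. By (2.1) and (3.1), the Euclidean distances between the points $f(z_\lambda)$ equal $\ell|\lambda-\lambda'|+O(\varepsilon r)$. Thus the vectors $(p_a-p_0)/\ell$ have Gram matrix $I+O(\varepsilon)$. Taking inner products with them shows that, for some Euclidean isometry $A$,
$$f(z_\lambda)=A(\ell\lambda)+O(\varepsilon r),\qquad\lambda\in\Gamma.\tag{A.1}$$

**Lemma A.1 (Interpolation on a grid).** *Let $(g,f)$ be a fit on a grid $Z$, and let $B\supset f(Z)$ be a ball of radius at most $3r$. If $F$ is uniformly smooth on $B$ and $|F|\le a$ on $f(Z)$, then $F=O_r(a+r^{k+3})$. The same holds with $B\times B$ and $f(Z)\times f(Z)$.*

*Proof.* By (A.1), after a rigid motion and division by $\ell$, the set $f(Z)$ is an $O(\varepsilon)$ perturbation of $\Gamma$. Its Vandermonde matrix therefore has a bounded inverse. So there are polynomial weights $w_p=O_r(1)$ on $B$ such that
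$$P(u)=\sum_{p\in f(Z)}w_p(u)P(p)\qquad\text{whenever }\deg P\le k+2.$$

Let $P$ be the Taylor polynomial of $F$ of degree $k+2$ at the center of $B$. Then $F-P=O_r(r^{k+3})$. For derivatives of order greater than $k+2$, this uses uniform smoothness and $r\le1$. Hence $P=O(a+r^{k+3})$ on $f(Z)$, and the formula gives $P=O_r(a+r^{k+3})$. In two variables, use the weights $w_p(u)w_q(v)$. ∎

**Lemma A.2 (Distance coordinates).** *Let $(g,f)$ be a fit on a set $S$ containing a grid. On $B(0,10r)$, the map $\psi$ in (3.2) is uniformly smooth and $d\psi=Q+O(\varepsilon)$ for an orthogonal matrix $Q$. It is a $(1+O(\varepsilon))$-bi-Lipschitz diffeomorphism onto its image, with uniformly smooth inverse. Moreover,*
$$\psi(f(y))=\psi^X(y)+O(\delta),\qquad y\in S.\tag{A.2}$$

*Proof.* We have
$$\psi_a(u)=-\frac12\int_0^1\partial_vd_g^2\big(u,p_0+t(p_a-p_0)\big)\cdot\frac{p_a-p_0}{\ell}\,dt .$$
Since $|p_a-p_0|\le2\ell$, this is uniformly smooth. By (2.1), $\nabla\psi_a=(p_a-p_0)/\ell+O(r)$, and (A.1) gives the claim about $d\psi$. The ball is convex, so the bi-Lipschitz bound and the bounds on the inverse follow. Finally, $f$ changes squared distances by $O(\delta r)$, which gives (A.2). ∎

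**Lemma A.3 (Comparison of two fits).** *Let $(g,f)$ and $(g',f')$ be fits on a set $S$ containing a grid $Z$. The map $\varphi$ in (3.3) is a uniformly smooth map $B(0,3r)\to B(0,10r)$, and $d\varphi$ is within $O(\varepsilon)$ of a constant orthogonal matrix. Moreover,*
$$\varphi\circ f=f'+O(\delta)\ \text{ on }S,\qquad\varphi^*g'=g+O_r(\delta/r),\qquad d_{g'}(\varphi u,\varphi v)=d_g(u,v)+O(\delta).$$

*Proof.* By (A.2), $\psi(p_0)=\psi'(p_0')+O(\delta)$. Lemma A.2 then gives
$$\psi(B(0,3r))\subset B(\psi'(p_0'),6r)\subset\psi'(B(0,10r)).$$
Hence $\varphi$ is well defined and has the stated regularity. The first estimate follows from (A.2) for the two fits.

The function
$$F(u,v)=d_{g'}^2(\varphi u,\varphi v)-d_g^2(u,v)$$
is uniformly smooth. By the first estimate, it is $O(\delta r)$ on $f(Z)\times f(Z)$. Since $r^{k+3}\le\delta r$, Lemma A.1 gives $F=O_r(\delta r)$. Applying $-\frac12\partial_u\partial_v$ on the diagonal proves the second estimate.

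Both $F$ and $\partial_vF$ vanish on the diagonal, so $|F(u,v)|\le C(\delta/r)|u-v|^2$. Dividing by the sum of the two distances proves the third estimate. ∎

**Lemma A.4 (A fit on each ball).** *For every $x\in X$ there is a fit $(g_x,f_x)$ on $B_X(x,r)$ such that $|f_x(y)|=d(x,y)+O(\varepsilon r)$ and every point of $B(0,r/2)$ is within $O(\varepsilon r)$ of the image.*

*Proof.* Condition P gives a fit $(g_x,f)$ on $Z_x$ with $f(x)=0$. Let $\psi$ be its distance coordinates. For $y,y'\in B_X(x,r)$, Condition P also gives a fit $(g',f')$ on $Z_x\cup\{y,y'\}$.

Apply Lemma A.3 on $Z_x$ to the map $\varphi=\psi^{-1}\circ\psi'$. By (A.2) for $f'$,
$$\psi(\varphi(f'y))=\psi^X(y)+O(\delta).$$
The right side does not involve $y'$, $g'$ or $f'$. Thus $\varphi(f'y)$ is independent of these choices up to $O(\delta)$. Define $f_x(y)$ to be this point for one such choice.

For an arbitrary pair $y,y'$, the last estimate of Lemma A.3 now gives
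$$d_{g_x}(f_xy,f_xy')=d_{g'}(f'y,f'y')+O(\delta)=d(y,y')+O(\delta).$$

By Condition F, $\psi_a^X(y)=E_x(y)_a-\ell/2+O(\varepsilon r)$. Also $\psi(u)=\psi(0)+Qu+O(\varepsilon r)$ and $\psi(0)=\psi^X(x)+O(\delta)$. Hence $f_x=Q^{-1}E_x+O(\varepsilon r)$. This shows that the image lies in $B(0,2r)$ and proves the remaining assertions. ∎

## Appendix B. Proof of the Finiteness Principle

We adapt two devices from FIKLN: a Whitney-type embedding of approximate charts, and their merging by a composition of cut-off projections. We give the full argument, since all derivatives must be controlled relative to the curved models.

**Proof of Theorem 4.1.**

*Step 1: approximate transition maps.* Choose a maximal $\ell$-separated set $\{x_i\}_{i\in\mathcal I}$, and let $(g_i,f_i)$ be the fits of Lemma A.4. By Condition F, each $x_i$ has at most $C$ of these points within distance $100\ell$.

When $d(x_i,x_j)\le100\ell$, apply Lemma A.3 to $f_i$ and $f_j$ on $B_X(x_i,r/2)$, with the grid $Z_{x_i}$. This gives $\varphi_{ji}$, with $\varphi_{ii}=\mathrm{id}$.

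Suppose $x_i,x_j,x_l$ are pairwise within $100\ell$. The map $\varphi_{lj}\varphi_{ji}-\varphi_{li}$ is uniformly smooth on $B(0,r)$ and is $O(\delta)$ on $f_i(Z_{x_i})$. By Lemma A.1 it is $O_r(\delta)$.

Now divide all lengths and coordinates by $\ell$. Put $\eta=\delta/\ell=O(\varepsilon)$ and $B_R=B(0,R)$. We have
$$\varphi_{ji}f_i=f_j+O(\eta),\qquad\varphi_{ji}^*g_j=g_i+O_1(\eta),\qquad\varphi_{lj}\varphi_{ji}=\varphi_{li}+O_1(\eta).\tag{B.1}$$
Each $\varphi_{ji}$ has bounded derivatives and is $C^1$-close to an isometry, with $|\varphi_{ji}(0)|=d(x_i,x_j)+O(\varepsilon)$. Also $g_i=I+O_1(\varepsilon)$. Finally,
$$\text{for every }u\in B_{10}\text{ and every }i,\text{ there is }j\text{ with }|\varphi_{ji}(u)|\le1.1.\tag{B.2}$$
Indeed, choose $y$ with $f_i(y)=u+O(\varepsilon)$, and then $x_j$ with $d(y,x_j)<1$.

*Step 2: embedding the charts.* Fix a smooth $\theta:\mathbb R^n\to[0,1]$ that equals one on $B_{11}$ and is supported in $B_{12}$. Let $H$ be the space of finitely supported families $z=(z_j)_{j\in\mathcal I}$ in $\mathbb R\times\mathbb R^n$, with the maximum norm. Let $\pi_jz$ be the $\mathbb R^n$ part of $z_j$.

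Define $\Psi_i:B_{10}\to H$ by
$$\Psi_i(u)_j=\big(\theta(\varphi_{ji}u),\ \theta(\varphi_{ji}u)\,\varphi_{ji}u\big)$$
if $d(x_i,x_j)\le100$, and by zero otherwise. This component vanishes when $d(x_i,x_j)>23$, and $\pi_i\Psi_i=\mathrm{id}$. By (B.1),
$$\Psi_j\circ\varphi_{ji}=\Psi_i+O_1(\eta)\quad\text{on }B_{10}\cap\varphi_{ji}^{-1}(B_{10}).\tag{B.3}$$

*Step 3: merging the images.* Fix a smooth $\mu:\mathbb R\times\mathbb R^n\to[0,1]$ with bounded derivatives. We require $\mu(t,v)=1$ if $t\ge3/4$ and $|v|\le2$, and $\mu(t,v)=0$ if $t\le2/3$ or $|v|\ge3$. Put
$$T_j(z)=z+\mu(z_j)\{\Psi_j(\pi_jz)-z\},$$
where the second term is zero when $\mu(z_j)=0$.

We claim that if $G=\Psi_i+O_1(\eta)$, then $T_jG=\Psi_i+O_1(\eta)$, and $T_jG=G$ unless $d(x_i,x_j)\le14$.

Suppose $G(u)_j\in\operatorname{supp}\mu$. Then $\theta(\varphi_{ji}u)\ge0.6$ and $\theta(\varphi_{ji}u)|\varphi_{ji}u|\le3.1$. It follows that $|\varphi_{ji}u|<6$, so $\theta=1$ nearby and in fact $|\varphi_{ji}u|\le3.1$. Thus $d(x_i,x_j)\le14$, and $\pi_jG=\varphi_{ji}+O_1(\eta)$ near $u$. The claim now follows from (B.3).

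Fix a linear order on $\mathcal I$. For finite $J\subset\mathcal I$, let $T_J$ apply the maps $T_j$, $j\in J$, in increasing order. By the claim, $T_J\Psi_i$ is the same map $\Phi_i$ for all $J$ containing $\{j:d(x_i,x_j)\le14\}$. At most $C$ factors act nontrivially, so
$$\Phi_i=\Psi_i+O_1(\eta).$$
In particular $\pi_i\Phi_i=\mathrm{id}+O_1(\eta)$, and $\Phi_i$ is an embedding.

For fixed $j$, take $J=\{l:d(x_l,x_j)\le30\}$ and write $T_J=T^+T_jT^-$. The map $\Sigma_j=T^+\Psi_j$ equals $\Psi_j+O_1(\eta)$, so it is injective on $B_2$. Let
$$U_{ji}=\{u\in B_{10}:|\varphi_{ji}u|<1.9\}.$$
If $U_{ji}$ is nonempty, then $\Phi_i=T_J\Psi_i$, and on $U_{ji}$ the cut-off in $T_j$ equals one at $T^-\Psi_i$. We obtain the exact factorization
$$\Phi_i=\Sigma_j\circ w_{ji}\quad\text{on }U_{ji},\qquad w_{ji}=\pi_jT^-\Psi_i=\varphi_{ji}+O_1(\eta).\tag{B.4}$$

*Step 4: the manifold.* Let $M=\bigcup_i\Phi_i(B_{10})$, and suppose $\Phi_i(u)=\Phi_{i'}(u')$. Comparing $i'$-components gives $u'=\varphi_{i'i}u+O(\eta)$, so $d(x_i,x_{i'})\le21$.

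Choose $j$ as in (B.2). Comparing $j$-components gives $u'\in U_{ji'}$. By (B.4) and the injectivity of $\Sigma_j$, we have $w_{ji}(u)=w_{ji'}(u')$. Both maps are local diffeomorphisms. Hence $\tau_{i'i}=\Phi_{i'}^{-1}\Phi_i$ is defined near $u$ and equals $w_{ji'}^{-1}w_{ji}$ there. By (B.1),
$$\tau_{i'i}=\varphi_{i'i}+O_1(\eta).\tag{B.5}$$
Thus the $\Phi_i$ form a smooth atlas. The resulting manifold is Hausdorff because it injects continuously into $H$.

We also need the converse statement:
$$\text{if }u\in B_{10}\text{ and }|\varphi_{i'i}u|\le9,\text{ then }\tau_{i'i}(u)\text{ is defined.}\tag{B.6}$$
Put $u_0=\varphi_{i'i}u$ and choose $j$ as in (B.2). Then $B(u_0,1/2)\subset U_{ji'}$. On this ball $w_{ji'}$ is $C^1$-close to an isometry, and $w_{ji'}(u_0)=w_{ji}(u)+O(\eta)$. So $w_{ji'}$ takes the value $w_{ji}(u)$, and (B.4) proves (B.6). By (B.2), the sets $\Phi_j(B_{1.2})$ therefore cover $M$.

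*Step 5: the metric.* Let $\chi\ge0$ be smooth, equal to one on $B_2$ and supported in $B_3$. Put $\chi_j=\chi\circ\Phi_j^{-1}$, extended by zero, and define
$$g=\frac{\sum_j\chi_j\,(\Phi_j)_*g_j}{\sum_j\chi_j}.$$
The denominator is at least one, and at most $C$ terms occur in any chart. By (B.1) and (B.5),
$$\Phi_i^*g=g_i+O_1(\eta)\quad\text{on }B_{10}.\tag{B.7}$$
Every point lies in some $\Phi_i(B_{1.2})$, and $\Phi_i^*g$ is $C^3$-close to $I$ on $B_{10}$. Hence $M$ is complete and has injectivity radius at least one.

By (B.7), the tensors $\nabla^j\mathrm{Rm}$ of $g$ and $g_i$ differ by $O(\eta)$. In the original units this difference is $O(\delta r^{-3-j})$, and the tensors of the model are $O(1)$. This proves assertion 3.

*Step 6: the map.* For $y\in X$, choose $i$ with $d(y,x_i)<1$ and put $\iota(y)=\Phi_i(f_iy)$. By (B.1), (B.5) and (B.6),
$$\iota(y)=\Phi_j(f_jy+O(\eta))\quad\text{whenever }d(y,x_j)\le8.\tag{B.8}$$
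The density statement in Lemma A.4 now gives assertion 2.

If $y,y'\in B_X(x_i,3)$, the minimizing curves between their images, for either $g$ or $g_i$, stay in $B_9$. By (B.7) and (B.8),
$$d_M(\iota y,\iota y')=d(y,y')+O(\eta).$$
This covers the case $d(y,y')\le1$.

If instead $d_M(\iota y,\iota y')\le1$ and $d(y,x_i)<1$, then $\iota(y')\in\Phi_i(B_{2.2})$. By (B.5) and (B.1), $|f_iy'|\le2.3$. So $y'\in B_X(x_i,3)$, and the same estimate applies. This proves assertion 1. ∎

**Proof of Corollary 4.1.** Use the given maps in place of those from Lemma A.4. Step 6 then shows that $\iota(X)$ is $C\delta$-dense.

From a chain joining $y$ to $y'$, select successive points at distances between $\ell/2$ and $\ell$, allowing a shorter last step. By the chain inequality, there are $T\le1+4d(y,y')/\ell$ steps, of total length at most $d(y,y')+T\delta$. Applying assertion 1 to each step bounds $d_M(\iota y,\iota y')$ from above.

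Conversely, divide a minimizing geodesic in $M$ into at most $1+2d_M(\iota y,\iota y')/\ell$ arcs of length at most $\ell/2$. Replace the division points by points of $\iota(X)$ within $C\delta$, and apply assertion 1 again. ∎

## Appendix C. Proof of Hölder Regularity

Assume the hypotheses of Theorem 4.2. We return to the original units.

**Lemma C.1 (Consecutive scales).** *Let $(M,g,\iota)$ and $(M',g',\iota')$ be constructed as in Appendix B at scales $r$ and $r'=r/2$, with accuracies $r^{s+1}$ and $(r')^{s+1}$. There is a diffeomorphism $\Theta:M'\to M$ such that*
$$d_M(\Theta\iota'y,\iota y)\le Cr^{s+1},\qquad|\nabla^j(\Theta_*g'-g)|_g\le C_jr^{s-j}\quad(j\ge0),$$
*where $\nabla$ is the connection of $g$.*

*Proof.* Put $\delta=r^{s+1}$, and use primes for objects at scale $r'$. For each $x_j'$, choose $i=i(j)$ with $d(x_i,x_j')<\ell$. Apply Lemma A.3 at scale $r'$ to $f_j'$ and $f_i$ on $B_X(x_j',r'/2)$. It gives a uniformly smooth map $\sigma_j$ with
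$$\sigma_jf_j'=f_i+O(\delta),\qquad\sigma_j^*g_i=g_j'+O_r(\delta/r).$$
This map sends $B(0,10\ell')$ into $B(0,6.1\ell)$. So $\Theta_j=\Phi_i\sigma_j(\Phi_j')^{-1}$ is defined on the whole $j$th chart of $M'$.

Suppose the charts $j$ and $l$ overlap. The uniformly smooth maps $\varphi_{i(j)i(l)}\sigma_l\varphi_{lj}'$ and $\sigma_j$ agree up to $O(\delta)$ on the image of the grid at $x_j'$. By Lemma A.1, they agree up to $O_r(\delta)$. Together with (B.5) and (B.6), this gives
$$\Phi_{i(j)}^{-1}\Theta_l\Phi_j'=\sigma_j+O_r(\delta)\quad\text{on the overlap.}$$

Let $\Theta(p)$ be the Riemannian center of mass (Karcher, 1977) of the points $\Theta_l(p)$, with weights $a_l$ proportional to $\chi_l'(p)$. It is the unique nearby solution $q$ of
$$\sum_la_l\exp_q^{-1}\Theta_l(p)=0 .$$
In the rescaled charts the metric has bounded derivatives of every order. By the implicit function theorem, $q$ is a smooth function of the weights and the points, with bounded derivatives. When the points coincide, it equals their common value. Hence
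$$\Phi_{i(j)}^{-1}\Theta\,\Phi_j'=\sigma_j+O_r(\delta).$$
Both estimates now follow from (B.7) and (B.8).

The map $\Theta$ is a local diffeomorphism whose differential is uniformly close to an isometry, and $M'$ is complete. It therefore covers every component of $M$ that it meets. It meets all of them, by the first estimate and the density of $\iota(X)$.

Suppose $\Theta p=\Theta q$. Choose $y,y'$ with $\iota'y$ and $\iota'y'$ within $C\varepsilon r$ of $p$ and $q$. Then $d_M(\iota y,\iota y')\le C\varepsilon r$. Assertion 1 of Theorem 4.1 at the two scales gives $d_{M'}(p,q)\le C\varepsilon r$. So $p$ and $q$ lie in one chart, on which $\Theta$ is injective, and $p=q$. ∎

**Proof of Theorem 4.2.** We use the dyadic summation familiar from the characterization of Hölder spaces by Campanato (1964).

Let $r_l=2^{-l}r_0$, for all $l\ge0$ with $r_l\ge\rho$. Use Lemma C.1 to identify the manifolds constructed at these scales with a single manifold $M$. We obtain metrics $g^{(l)}$ and maps $\iota_l$. The differences $D_l=g^{(l+1)}-g^{(l)}$ satisfy
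$$|\nabla^jD_l|\le C_jr_l^{s-j}$$
with respect to $g^{(l)}$. Since $\sum_lr_l^s=O(\varepsilon)$, all these metrics agree up to a factor $1+O(\varepsilon)$.

Fix a chart $\Phi_i$ from the scale $r_0$. We claim that in this chart
$$|\partial^jg^{(l)}|\le C_jr_l^{-j},\qquad|\partial^jD_l|\le C_jr_l^{s-j}.\tag{C.1}$$
The case $j=0$ was just shown. Assume (C.1) for all orders below $j$, and put $a_l=r_l^j\sup|\partial^jg^{(l)}|$.

Express $\partial^jD_l$ through covariant derivatives of $D_l$ and derivatives of the Christoffel symbols of $g^{(l)}$. The derivative $\partial^jg^{(l)}$ occurs only linearly, multiplied by $D_l$. The other terms are controlled by the induction hypothesis. Thus
$$r_l^j|\partial^jD_l|\le Cr_l^s(1+a_l),\qquad a_{l+1}\le a_l+Cr_l^s(1+a_l).$$
By (B.7), $a_0\le C$. Since $\sum_l r_l^s$ is bounded, so is the sequence $a_l$. This proves (C.1).

Put $g=g^{(0)}+\sum_lD_l$ and $\alpha=s-k\in(0,1)$. By (C.1), the series converges in $C^k$, and
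$$\sum_l|\partial^kD_l(u)-\partial^kD_l(v)|\le C\sum_l\min\{r_l^\alpha,\ r_l^{\alpha-1}|u-v|\}\le C|u-v|^\alpha .$$
By (B.7), the difference between $g^{(0)}$ and the model of the chart satisfies the same bounds as $D_0$. Hence $\|g\|_{C^s}\le C$ and $g=I+O(\varepsilon)$ in the chart. Affine recentering gives the required $C^s$ charts. The metric $g$ is complete because it is uniformly equivalent to $g^{(0)}$.

Let $\iota$ be the last of the maps $\iota_l$ if $\rho>0$, and their limit if $\rho=0$. For every $l$,
$$d_M(\iota y,\iota_ly)\le Cr_l^{s+1},\qquad g=\{1+O(r_l^s)\}\,g^{(l)}.\tag{C.2}$$
This gives the density assertions.

If $0<d(y,y')\le r_0/1000$, take the largest available $l$ with $d(y,y')\le r_l/1000$. Then $r_l\le C\max\{d(y,y'),\rho\}$, and (4.1) follows from (C.2) and Theorem 4.1. If $d_M(\iota y,\iota y')\le r_0/2000$, the same two results with $l=0$ give $d(y,y')\le r_0/1000$, and the previous case applies.

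When $\rho=0$, (4.1) shows that $\iota$ is injective, is bi-Lipschitz at small distances, and preserves the lengths of curves. If $X$ is complete, the image is closed as well as dense, so $\iota$ is onto. If $X$ is also a length space, then $\iota$ is an isometry. ∎

## Appendix D. Verification of the Conditions

**Proof of Proposition 4.1.** Fix $x\in X$. Use normal coordinates at $\iota(x)$ in the first case, and the given chart in the second. Let $\bar g$ be the Taylor polynomial of $g$ of degree $k$ at the origin. We claim that the coefficients of $\bar g-I$ are $O(c)$ and that
$$|g(u)-\bar g(u)|\le Cc|u|^s.\tag{D.1}$$
In the second case this is Taylor's theorem.

In the first case, work in a parallel frame along a unit-speed radial geodesic. Let $J$ be the matrix solution of $J''=-R(t)J$ with $J(0)=0$ and $J'(0)=I$. The metric in normal coordinates is $A^\top A$, where $A(t)=J(t)/t$ satisfies
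$$A(t)=I-t^2\int_0^1\sigma(1-\sigma)R(\sigma t)A(\sigma t)\,d\sigma .$$
The derivatives of $R$ up to order $m$ are $O(c)$. Differentiating the equation shows that those of $A$ are bounded, so those of the integral are $O(c)$. Hence $A-I$ has an expansion of degree $m+1$ with coefficients $O(c)$ and remainder $O(ct^{m+2})$. This holds uniformly in the direction of the geodesic, which proves the claim.

For small $c$, the polynomial $\bar g$ is therefore a model. Minimizing curves for $g$ or $\bar g$ between points of $B(0,2r)$ remain in $B(0,10r)$. By (D.1), their lengths differ by at most $Ccr^{s+1}\le\delta/2$. So $\iota$, read in the chart, has distortion at most $\delta$ on all of $B_X(x,r)$. This proves Condition P.

By (2.1), the Euclidean distortion of the same map is at most $\delta+Cr^2\le\varepsilon r$. Given $u\in B(0,r)$, choose $y$ with $\iota(y)$ within $\varepsilon r/10$ of the point with coordinates $(1-\varepsilon/2)u$. Then $y\in B_X(x,r)$, and its coordinates are within $\varepsilon r$ of $u$. This proves Condition F. ∎

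**Proof of Theorem 4.3.** Theorem 4.2 shows that (b) implies (a). Proposition 4.1, applied after scaling with $\iota=\mathrm{id}$, shows that (a) implies (b).

Let $s>2$ and assume (a). The Christoffel symbols are uniformly bounded in a Hölder class above $C^1$. The exponential maps are therefore diffeomorphisms on balls of a uniform radius. Thus geodesics are uniformly extendable, and (c) holds.

Now assume (c). It remains to verify Condition F at all small scales. Let $x_j\in X$ and $r_j\to0$, and let $Y$ be an ultralimit of the pointed spaces $(X,d/r_j,x_j)$.

Since $N\ge n+3$, Condition P and (2.1) show that every set of at most $n+3$ points of $Y$ embeds isometrically in $\mathbb R^n$. By the theorem of Menger (1928), a metric space with this property embeds isometrically in $\mathbb R^n$. By uniform extendability, any two points of $Y$ lie on a complete line in $Y$. Hence $Y$ is an affine subspace of some dimension $n'\le n$. As $Y$ is proper, the rescaled balls converge to its balls in the pointed Gromov–Hausdorff sense along the ultrafilter.

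Arguing by contradiction, we obtain the following. For every $\varepsilon'>0$ there is $r'>0$ such that each ball $B_X(x,r)$ with $r\le r'$ is $\varepsilon'r$-close to a Euclidean $r$-ball of some dimension $n'(x,r)\le n$.

Unit balls of different dimensions are at positive Gromov–Hausdorff distance, and balls in a geodesic space vary continuously with their centers and radii. So for small $\varepsilon'$, the function $n'(x,r)$ is locally constant. Since $X\times(0,r']$ is connected, it is a constant $n'$.

If $\varepsilon'$ is small compared with $\lambda\in(0,1)$, each such ball is covered by at most $C\lambda^{-n'}$ balls of radius $\lambda r$. Choose $\lambda$ with $C\lambda^{1/2}<1$ and iterate. This shows that $X$ is locally compact, hence separable, and has Hausdorff dimension at most $n'+1/2$. Therefore $n'=n$. Taking $\varepsilon'$ small compared with $\varepsilon_0$ gives Condition F, and (b) follows. ∎
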